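\documentclass[a4paper,11pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,mathtools,esint,paralist}
\usepackage[hmargin=2.8cm,vmargin=2.2cm]{geometry}
\usepackage[hidelinks]{hyperref}

\numberwithin{equation}{section}
\newtheorem{proposition}{Proposition}[section]
\newtheorem{theorem}[proposition]{Theorem}
\newtheorem{lemma}[proposition]{Lemma}
\newtheorem{corollary}[proposition]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[proposition]{Definition}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\N}{\mathcal{N}}
\newcommand{\E}{\mathcal{E}_\varepsilon}
\newcommand{\Esg}{\mathcal{E}^{\mathrm{sg}}}
\newcommand{\e}{\varepsilon}
\newcommand{\dif}{\mathrm{d}}
\newcommand{\loc}{\mathrm{loc}}
\newcommand{\step}[1]{\medskip\noindent\emph{#1}}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\len}{len}
\DeclareMathOperator{\tr}{tr}

\title[Ginzburg--Landau relaxation in higher dimensions]{Ginzburg--Landau relaxation for harmonic maps in higher dimensions: the vacuum manifolds for which minimisers converge}
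\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We determine the compact vacuum manifolds $\N$ for which minimisers of a Ginzburg--Landau type energy under a Dirichlet condition converge to a singular harmonic map in dimension $n\ge3$.
When $\pi_1(\N)$ has a finite commutator subgroup, as is the case for every compact homogeneous space, and the boundary datum is tame, minimisers are bounded in $W^{1,p}$ up to the boundary for every $p<2$. Up to a subsequence they converge to a minimising harmonic map outside a closed set of codimension two, which carries a stationary varifold.
For every other vacuum manifold, we construct a smooth domain and a fixed tame datum for which a sequence of minimisers is unbounded in $W^{1,1}_\loc$ outside every closed set of vanishing $(n-1)$--dimensional measure.
We also prove that for smooth potentials all the derivatives converge away from singularities, which answers a question of Monteil, Rodiac and Van Schaftingen.
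\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Let $\N\subset\R^\nu$ be a smooth compact connected manifold without boundary, let $\Omega\subset\R^n$ be a smooth bounded domain and let $g\in W^{1/2,2}(\partial\Omega,\N)$. The Dirichlet problem for \emph{harmonic maps} asks for a minimiser of $\int_\Omega|Du|^2$ among the maps $u\in W^{1,2}(\Omega,\N)$ with trace $g$. When $\N$ is not simply connected there may be no such map at all. In the \emph{Ginzburg--Landau relaxation} one minimises instead, among the maps $u\in W^{1,2}(\Omega,\R^\nu)$ with trace $g$, the energy
\begin{equation}\label{eq_energy}
 \E(u;\Omega)\coloneqq\int_\Omega e_\e(u),\qquad e_\e(u)\coloneqq\frac{|Du|^2}{2}+\frac{F(u)}{\e^2}.
\end{equation}
Throughout this work, the potential $F\in\mathcal C(\R^\nu,[0,+\infty))$ vanishes exactly on $\N$, and there are positive constants $m_F,M_F,R$ such that $\N\subset B_R$ and
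\begin{gather}
 m_F\dist(y,\N)^2\le F(y)\le M_F\dist(y,\N)^2\quad\text{in a neighbourhood of $\N$},\label{hyp_nondeg}\\
 F(Ry/|y|)\le F(y)\quad\text{if $|y|\ge R$}.\label{hyp_radial}
\end{gather}
Minimisers exist, and a truncation shows that they satisfy $|u|\le R$. The relaxation serves its purpose when they converge as $\e\to0$, up to a subsequence and outside a small set, to a harmonic map.

In the plane this is always the case. The result goes back to Bethuel, Brezis and H\'elein \cite{BBH} and Struwe \cite{Struwe} for the circle. It is due to Canevari \cite{Can15} and, with a renormalised energy that locates the singularities, to Monteil, Rodiac and Van Schaftingen \cite{MRVS} for an arbitrary $\N$.

When $n\ge3$, convergence has been established in two situations. The first is that of the circle with its standard potential, treated by Lin and Rivi\`ere \cite{LR} and further in \cite{BBO,BBBO,BBM,BOS}; the proofs rest on the conservation law that comes from the rotational symmetry. The second is that of a \emph{finite} fundamental group, where one relies on the compactness of the universal covering. It was treated by Canevari \cite{Can17} for the Landau--de Gennes model, by Bulanyi, Van Schaftingen and Van Vaerenbergh \cite{BVV} for the $p$--harmonic relaxation in three dimensions, and by Canevari, Fu and Wang \cite{CFW1,CFW2} for \eqref{eq_energy}. For abelian fundamental groups, the $\Gamma$--convergence theorem of Canevari and Orlandi \cite{CO} describes the energy and the topological singular set, rather than the maps themselves.

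Our main result (Theorems~\ref{thm_convergence} and~\ref{thm_divergence}) decides the question for every vacuum manifold: \emph{in any dimension $n\ge3$, minimisers converge for every smooth domain and every tame boundary datum if and only if the commutator subgroup of $\pi_1(\N)$ is finite.} The tame data are defined in \S\ref{sec_tame}. They include the Lipschitz maps and the maps that have the usual singularities along a submanifold of dimension $n-3$.

When the commutator subgroup is finite, minimisers are bounded in $W^{1,p}(\Omega)$ for every $p<2$. They converge in $W^{1,2}_\loc(\Omega\setminus S)$ to a minimising harmonic map, where $S$ is a closed set of finite $(n-2)$--dimensional measure that carries a stationary varifold. No symmetry of $\N$ or $F$ is needed. Even for finite fundamental groups, the bound up to the boundary was known for \eqref{eq_energy} only on strongly convex three-dimensional domains \cite{CFW2}.

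When the commutator subgroup is infinite, we construct a domain and a datum, independent of $\e$, for which a sequence of minimisers has no subsequence that is bounded in $W^{1,1}_\loc(\Omega\setminus S)$, whatever the closed set $S$ with $\mathcal H^{n-1}(S)=0$. The convergence theorem of \cite{MRVS} for an arbitrary vacuum manifold is thus specific to the plane.

The first alternative contains every vacuum manifold that arises from the breaking of a compact symmetry group. Indeed, if $\N=K/H$ with $K$ a compact connected Lie group, the image of $\pi_1(K)$ in $\pi_1(\N)$ is central and of finite index, and Schur's theorem \cite[10.1.4]{Rob} applies. This covers the \emph{B phase of superfluid helium-3}, with $\pi_1(\N)\simeq\Z\times\Z/2\Z$, and the \emph{cyclic phase of spin-2 condensates}, whose fundamental group is both infinite and nonabelian \cite{Mermin,KU}. The second alternative contains the Klein bottle and all the closed surfaces of negative Euler characteristic.

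The main difficulty in the first alternative is the absence of a conservation law. We show that central elements of $\pi_1(\N)$ can replace the missing symmetry. A map can be \emph{twisted} by a central loop across thin walls, and when the thickness of the walls is adapted to the local energy, the cost is linear in the gradient, as in an Euler--Lagrange equation. This is enough to run the Lipschitz truncation method of Acerbi and Fusco \cite{AF}, in the form given to it by Lewis \cite{Lewis} for very weak solutions. In the second alternative, a defect runs along the boundary and can be shortened if its charge matches that of a small dipole of the datum. As $\e$ decreases, the charge to be matched runs through an infinite conjugacy class.

We do not know whether the first alternative holds for every datum in $W^{1/2,2}(\partial\Omega,\N)$, and we do not address the minimality of the limiting varifold. Our counterexample has a disconnected boundary, and its datum is Lipschitz only away from a set of dimension $n-2$.

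Finally, Monteil, Rodiac and Van Schaftingen \cite[\S9.4]{MRVS} raised the question of higher-order interior convergence for a general potential. We prove that all the derivatives converge when $F$ is smooth, for every $\N$ and every $n\ge2$ (Theorem~\ref{thm_smooth}).

\medskip
We begin with constructions of mappings into $\N$ (\S\ref{sec_prelim}) and with upper bounds on the energy and on the vorticity (\S\ref{sec_upper}). The uniform Sobolev estimates are proved in \S\ref{sec_sobolev} and give the convergence of minimisers in \S\ref{sec_convergence}. The counterexample is built in \S\ref{sec_divergence}, and higher-order convergence is treated in \S\ref{sec_smooth}.

\section{Boundary data and mappings into the vacuum manifold}\label{sec_prelim}

We set $G\coloneqq\pi_1(\N)$, $L\coloneqq\log\frac1\e$ and $\N_r\coloneqq\{\dist(\cdot,\N)<r\}$. We fix $\delta\in(0,\frac18)$ such that the nearest point retraction $\Pi$ onto $\N$ is smooth on $\N_{5\delta}$. Until \S\ref{sec_smooth} we assume that $n\ge3$.

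The notation $a\lesssim b$ means that $a\le Cb$, where $C$ depends only on $n$, $\N$, $F$, $\Omega$ and the constant $M$ below, and $\e$ is small in terms of the same quantities. All the maps $v$ into $\R^\nu$ that we consider satisfy $|v|\lesssim1$, so that $F(v)$ is comparable to $\dist(v,\N)^2$. On a set of lower dimension, $\E$ is computed with tangential derivatives.

Following Fuglede \cite{Fuglede}, a property holds for \emph{almost every} Lipschitz path or cell if there is a locally summable Borel function such that the property holds whenever this function is summable over the cell and over its faces. In this sense the restrictions of a $W^{1,2}$ map are $W^{1,2}$ maps, have compatible traces and obey the chain rule.

\subsection{Tame boundary data}\label{sec_tame}

\begin{definition}\label{def_tame}
A map $g:\partial\Omega\to\N$ is \emph{tame} if it is the trace of a map $W\in W^{1,2}_\loc(\R^n,\R^\nu)$ for which there are a non-empty compact set $\Sigma\subset\partial\Omega$ and a constant $M$ such that $|W|\le M$ and, for every $x\in\R^n$ and $r\le1$,
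\[
 \int_{B_r(x)}|DW|^2\le Mr^{n-2},\qquad |DW|\le\frac{M}{\dist(\cdot,\Sigma)},\qquad |\{\dist(\cdot,\Sigma)<r\}|\le Mr^2.
\]
\end{definition}

For example, $g$ is tame if $|Dg|\le C/\dist(\cdot,\Sigma)$, where $\Sigma$ is a finite union of compact submanifolds of dimension at most $n-3$. Indeed, its extension by averaging obeys the same pointwise bound, which implies the integral one.

We fix a ball $B$ containing the unit neighbourhood of $\Omega$. After a cut-off and a composition with a Lipschitz map that equals $\Pi$ near $\N$, we may assume that $W$ is a constant of $\N$ outside $B$ and that, for some $c_0>0$,
\begin{equation}\label{eq_W_in_N}
 W(x)\in\N\qquad\text{if $\dist(x,\partial\Omega)\le c_0\dist(x,\Sigma)$}.
\end{equation}

\subsection{Singular retractions}
Let $K$ be a finite union of closed cubes of a regular grid, let $K_0$ be the union of some of them and let $K^k$ be the $k$--skeleton. Let $X$ be the part of the dual skeleton of codimension $k+1$ that lies outside the interior of $K_0$. We project radially from the centres of the faces of dimension larger than $k$ that are not contained in $K_0$, by decreasing dimension. This gives a retraction
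\begin{equation}\label{eq_retraction}
 P_k:K\setminus X\to K_0\cup K^k,\qquad |DP_k|\le C/\dist(\cdot,X),
\end{equation}
which keeps every point in its cube. We denote by $K'\subset\N_{4\delta}$ the union of the cubes of a fine grid of $\R^\nu$ that meet $\N_{3\delta}$.

The next lemma is the averaging argument of Hardt, Kinderlehrer and Lin \cite{HKL,HL}.

\begin{lemma}\label{lem_reference}
There are maps $w_a$ with trace $g$, indexed by the points $a$ of a ball, that coincide with $W$ wherever $W\in\N$ and satisfy
\[
 \fint e_\e(w_a)\,\dif a\lesssim L|DW|^2+1,\qquad\fint|Dw_a|\,\dif a\lesssim|DW|.
\]
\end{lemma}

\begin{proof}
Take for $K$ a large cube and $K_0=K'$. Since $\N$ is connected, $\Pi|_{K'}$ has a Lipschitz extension $K_0\cup K^1\to\N$; let $P$ be its composition with $P_1$. Let $\chi$ be a Lipschitz cut-off that vanishes on $\N$ and equals $1$ outside $\N_\delta$. For $|a|<\delta/2$ set
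\[
 W_a\coloneqq W-\chi(W)a,\qquad w_a\coloneqq\min\{1,\dist(W_a,X)/\e\}\,P(W_a).
\]
Where $\chi(W)<1$, the point $W_a$ stays at a fixed distance from $X$. Elsewhere it is uniformly distributed in a ball. As $X$ has codimension two, the means of $\max\{\dist(W_a,X),\e\}^{-2}$ and of $\dist(W_a,X)^{-1}$ are $\lesssim L$ and $\lesssim1$ respectively, and $\dist(W_a,X)<\e$ for a proportion $\lesssim\e^2$ of the parameters.
\end{proof}

\subsection{Fundamental groups with a finite commutator subgroup}

\begin{lemma}\label{lem_group}
If $[G,G]$ is finite, then there are an integer $b\ge0$, a homomorphism $\zeta$ from $\Z^b$ to the centre of $G$, and a smooth compactly supported $\R^b$--valued one-form $\omega$ on $\R^\nu$, closed on $\N_{4\delta}$, such that $\int_{\zeta(k)}\omega=k$ for $k\in\Z^b$ and
\begin{enumerate}[(i)]
\item every path $\alpha$ in $\N$ is homotopic, with fixed endpoints, to a path of length $\lesssim1+|\int_\alpha\omega|$,
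\item every null-homotopic loop $\beta\in W^{1,2}(\mathbb S^1,\N)$ has an extension to the disk with values in $\N$ and Dirichlet energy $\lesssim1+\int|\beta'|^2$.
\end{enumerate}
\end{lemma}

\begin{proof}
Each conjugacy class lies in a coset of $[G,G]$ and is thus finite. The centre is the intersection of the centralisers of finitely many generators, so it has finite index and contains a subgroup $\zeta(\Z^b)\simeq\Z^b$ of finite index in $G$. This subgroup injects into the abelianisation, so $\zeta^{-1}$ extends to a homomorphism $G\to\R^b$. We represent it by a closed form on $\N$, which we pull back by $\Pi$ and cut off. Its primitive $A:\widetilde\N\to\R^b$ on the universal covering is equivariant for two cocompact actions of $\Z^b$, and is therefore a Lipschitz quasi-isometry. This proves (i).

For (ii), let $\ell$ be the length of $\beta$. Linear interpolation between the two parametrisations joins $\beta$ to its constant speed parametrisation through an annulus of energy $\lesssim\int|\beta'|^2$. We may thus assume that $\beta$ is a $C\ell$--Lipschitz map on the boundary of the unit square. Lift it to $\widetilde\beta$, extend $A\circ\widetilde\beta$ to a $C\ell$--Lipschitz map on the square, and divide the square into cells of side comparable to $1/(1+\ell)$. Send each interior vertex to a point of $\widetilde\N$ whose image by $A$ is at bounded distance from the value of the extension, and each interior edge to a shortest path. After rescaling, the boundaries of the cells are uniformly Lipschitz loops. By compactness they bound uniformly Lipschitz disks, and the total energy is $\lesssim(1+\ell)^2$.
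\end{proof}

When $\N=\mathbb S^1$, the phase of a map can be changed by multiplying it by $e^{-2\pi i\theta}$. The next lemma is a substitute for this operation.

\begin{lemma}[Twisting]\label{lem_twist}
Assume that $[G,G]$ is finite. Let $u\in W^{1,2}_\loc(\R^n,\R^\nu)$ with $|u|\lesssim1$, and let $\theta:\R^n\to\R^b$ be Lipschitz. There are maps $v_a\in W^{1,2}_\loc(\R^n,\R^\nu)$, defined for almost every $a$ in a ball, such that
\begin{enumerate}[(i)]
\item $v_a=u$ wherever $\theta\in\Z^b$, and $\fint e_\e(v_a)\,\dif a\lesssim e_\e(u)+|D\theta|^2$,
\item for almost every path $\alpha$ along which $u\in\N_\delta$, one has $v_a\in\N_\delta$ along $\alpha$ and
\[
 \Bigl|\int_\alpha v_a^*\omega-\int_\alpha(u^*\omega-\dif\theta)\Bigr|\lesssim1;
\]
if moreover $\alpha$ is closed and $\Pi\circ u\circ\alpha$ is null-homotopic, then so is $\Pi\circ v_a\circ\alpha$.
\end{enumerate}
\end{lemma}

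\begin{proof}
Let $K=K'\times(\R^b/\Z^b)$ and $K_0=K'\times[-\frac14,\frac14]^b$. Because $\zeta$ is central, the formula $(c,k)\mapsto\Pi_*(c)\zeta(k)^{-1}$ defines a homomorphism $\pi_1(K)=\pi_1(K')\times\Z^b\to G$. Hence the map $(y,t)\mapsto\Pi(y)$ on $K_0$ has a Lipschitz extension $K_0\cup K^2\to\N$ that induces this homomorphism. Let $\Phi:K\setminus X\to\N$ be its composition with $P_2$, where $X$ now has codimension three.

A loop of $K\setminus X$ that is null-homotopic in $K$ has a null-homotopic image under $\Phi$. Moreover, $\Phi^*\omega-(\omega-\dif t)$ has zero periods on the compact complex $K_0\cup K^2$, and $P_2$ keeps points in their cubes. The integral of this form along any path of $K\setminus X$ is therefore bounded.

Let $\chi$ be a Lipschitz cut-off on $\R^b/\Z^b$ with $\chi(0)=0$ and $\chi=1$ outside $[-\frac18,\frac18]^b$. Let $\chi_1$ be a cut-off supported in $\N_{2\delta}$ and equal to $1$ on $\N_\delta$. For $a\in\R^{\nu+b}$ with $|a|<\delta/2$ we set
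\[
 U_a\coloneqq(u,\theta)-\chi(\theta)a,\qquad v_a\coloneqq u+\chi_1(u)\bigl(\Phi(U_a)-\Pi(u)\bigr).
\]
Then $v_a=u$ where $\theta\in\Z^b$, and $\dist(v_a,\N)\le\dist(u,\N)$ where $u\in\N_\delta$. Thus $F(v_a)\lesssim F(u)$ everywhere.

As in Lemma~\ref{lem_reference}, the mean of $\dist(U_a,X)^{-2}$ is bounded, this time without a logarithm. For almost every $a$, the function $(1+|DU_a|^2)/\dist(U_a,X)^2$ is thus locally summable on $\{u\in\N_{2\delta}\}$. Approximating $\Phi$ by $\min\{1,k\dist(\cdot,X)\}\Phi$ with $k\to\infty$ shows that $v_a\in W^{1,2}_\loc$, and (i) follows. Along a path on which this function is summable, $\log\dist(U_a,X)$ is in $W^{1,2}$, so that $U_a$ avoids $X$. Since $|v_a-\Phi(U_a)|<\delta$ on the path, (ii) follows from the two properties of $\Phi$.
\end{proof}

\subsection{Lower bounds on squares}
For a loop $\gamma$ in $\N$, let $\len(\gamma)$ be the least length in its free homotopy class. Only finitely many classes have length below a given bound. The \emph{singular energy} $\Esg(\gamma)$ is the infimum of $\sum_i\len(\gamma_i)^2/(4\pi)$ over all the ways of writing the class of $\gamma$ as a product of conjugates of loops $\gamma_i$.

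We use the following planar estimate, valid for every $\N$ (\cite{Can15} and \cite[Proposition~6.2]{MRVS}). If $D\subset\R^2$ is a disk or a square and $v\in W^{1,2}(D,\R^\nu)$ has a trace $\gamma\in W^{1,2}(\partial D,\N)$, then
\begin{equation}\label{eq_planar}
 \E(v;D)+C\int_{\partial D}|\gamma'|^2\ge\Esg(\gamma)\log\frac1{C\e\,\Esg(\gamma)},
\end{equation}
where $C$ depends only on $D$ and $F$.

\begin{lemma}\label{lem_square}
There is $\eta_0>0$ with the following property. Let $\sigma$ be a square of side $s\in[\e^{2/3},1]$, let $v\in W^{1,2}(\sigma,\R^\nu)$ have a trace in $W^{1,2}(\partial\sigma)$, and let $I\coloneqq\E(v;\sigma)+s\,\E(v;\partial\sigma)$.
\begin{enumerate}[(i)]
\item If $I\le\eta_0L$, then $v(\partial\sigma)\subset\N_\delta$ and $\Pi\circ v|_{\partial\sigma}$ is null-homotopic.
\item If $\omega$ is as in Lemma~\ref{lem_group}, then $|\int_{\partial\sigma}v^*\omega|\lesssim I/L$.
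\end{enumerate}
\end{lemma}

\begin{proof}
We rescale to $s=1$, which replaces $\e$ by $\e'\le\e^{1/3}$, and we let $J\le I$ be the energy on $\partial\sigma$. If $J\ge\e'^{-1/2}$, then (i) is void and $\int_{\partial\sigma}|v'|\lesssim J^{1/2}\le\e'^{1/4}J\lesssim J/L$.

Otherwise the one-dimensional Sobolev inequality gives $\dist(v,\N)^2\lesssim\e'J\le\e'^{1/2}$ on $\partial\sigma$. We extend $v$ to the doubled square by interpolating linearly between $v$ and $\gamma=\Pi\circ v|_{\partial\sigma}$, at a cost $\lesssim J$. Since $\Esg(\gamma)\lesssim J\le\e'^{-1/2}$, the estimate \eqref{eq_planar} gives $\Esg(\gamma)L\lesssim I$. Non-trivial loops have length bounded from below. Hence $\Esg(\gamma)\gtrsim1$ unless $\gamma$ is null-homotopic, and $\Esg(\gamma)\gtrsim|\int_\gamma\omega|$.
\end{proof}

\section{Upper bounds on the energy and on the vorticity}\label{sec_upper}

In this section and the next one, $g$ is tame and $u$ minimises $\E(\cdot\,;\Omega)$ with trace $g$. Comparison with the maps $w_a$ gives
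\begin{equation}\label{eq_global}
 \E(u;\Omega)\lesssim L.
\end{equation}

\subsection{Monotonicity up to the boundary}
We set $\Theta(x,r)\coloneqq r^{2-n}\E(u;\Omega\cap B_r(x))$.

\begin{proposition}\label{prop_monotonicity}
There is a constant $r_1\in(0,1)$ such that for every $x\in\R^n$,
\begin{enumerate}[(i)]
\item $\Theta(x,r)\le C_\beta r^{-\beta}L$ for every $\beta>0$ and $r\le1$,
\item $\Theta(x,r)\lesssim\Theta(x,s)+1$ if $r\le s\le r_1\min\{1,\dist(x,\Sigma)\}$.
\end{enumerate}
\end{proposition}

\begin{proof}
By the classical monotonicity formula, which follows from variations of the domain, $\Theta(x,\cdot)$ is non-decreasing as long as the ball lies in $\Omega$. A ball that meets $\partial\Omega$ lies in a ball of twice the radius centred on $\partial\Omega$. It is thus enough to treat $x\in\partial\Omega$.

We flatten the boundary by a diffeomorphism that sends $x$ to $0$ and whose differential at $x$ is an isometry. This changes energies at scale $r$ by a factor $1+O(r)$. In the new coordinates, let
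\[
 \vartheta(r)\coloneqq r^{2-n}\int_{\{x_n>0\}}\chi(|x|/r)\,e_\e(u),
\]
where $\chi$ is smooth and non-increasing, equal to $1$ on $[0,\frac12]$ and to $0$ on $[1,+\infty)$. We claim that if $t>0$ is small, if $r\le t^2$ and if $w$ is any map with trace $g$, then
\begin{equation}\label{eq_almost_monotone}
 -r\vartheta'(r)\lesssim t\,\vartheta(4r)+t^{-3}r^{2-n}\E(w;B_{2r}^+).
\end{equation}

We rescale to $r=1$ and let $V(x)=\chi(|x|)x$ and $u_t(x)=u(x+tV(x))$. A change of variables gives
\[
 \E(u_t;B_2^+)\le(1+Ct^2)\,\E(u;B_2^+)+t\vartheta'(1),
\]
where the non-positive term $-t\int(2\chi F(u)/\e^2+|x||\chi'||\partial_ru|^2)$ has been discarded. We now restore the trace. Let $h(x')$ be $t^2$ times a cut-off that equals $1$ for $|x'|\le1$ and vanishes for $|x'|\ge\frac32$. We replace $u_t$ by
\[
 \begin{cases}
 w\bigl(x'+\frac{tx_n}{h}V(x',0),\,\min\{x_n,h-x_n\}\bigr)&\text{if $0<x_n<h$},\\
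 u_t\bigl(x',\frac{x_n-h}{1-h}\bigr)&\text{if $h<x_n<1$}.
 \end{cases}
\]
This map has trace $g$. The first change of variables is two-to-one, has Lipschitz constant $\lesssim1/t$ and has Jacobian bounded from below. The second multiplies the energy by at most $1+Ct^2$. The minimality of $u$ gives \eqref{eq_almost_monotone}.

Let $\vartheta^*(r)$ be the supremum of $\vartheta$ between $r$ and some fixed larger radius. Integrating \eqref{eq_almost_monotone}, we find
\[
 \vartheta^*(r)\le(1+Ct)\,\vartheta^*(2r)+Ct^{-3}r^{2-n}\E(w;B_{4r}^+)
\]
when $2r\le t^2$ and $8r$ is below that radius. For (i) we take $w=w_a$ and average over $a$, so that the last term is $\lesssim t^{-3}L$. We then iterate with a fixed $t$, small in terms of $\beta$, starting from \eqref{eq_global}. For (ii) we take $w=W$. By \eqref{eq_W_in_N} it is $\N$--valued on $B_s$, and $|DW|\lesssim1/s$ there. With $t=(2r/s)^{1/2}$, the last term is $\lesssim(r/s)^{1/2}$, and both errors are summable over dyadic values of $r$.
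\end{proof}

\subsection{Decomposition of the phase}
From now on and until the end of \S\ref{sec_convergence}, $[G,G]$ is finite. Let $\bar u_a$ be equal to $u$ in $\Omega$ and to $w_a$ outside, and let
\[
 j\coloneqq\fint\bar u_a^*\omega\,\dif a.
\]
Thus $j=u^*\omega$ in $\Omega$. Outside $\Omega$ one has $|j|\lesssim|DW|$, and $j=W^*\omega$ wherever $W\in\N$.

\begin{proposition}\label{prop_phase}
For every $p\in(1,2)$ there is $\varphi\in W^{1,p}_\loc(\R^n,\R^b)$, equal to an element of $\Z^b$ on each component of $\R^n\setminus\bar\Omega$, such that $\xi\coloneqq j-\dif\varphi$ satisfies $\|\xi\|_{L^p(\R^n)}\le C_p$.
\end{proposition}

When $\N=\mathbb S^1$, such decompositions are used in \cite{BBO,BBBO}. The bound \eqref{eq_vorticity} below is a version of the Jacobian estimate of Jerrard and Soner \cite{JS}.

\begin{proof}
The function $\bar e\coloneqq\fint e_\e(\bar u_a)\,\dif a$ vanishes outside $B$. By Lemma~\ref{lem_reference} and Proposition~\ref{prop_monotonicity},
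\[
 \int\bar e\lesssim L,\qquad\int_{B_r(x)}\bar e\le C_\beta r^{n-2-\beta}L\quad\text{for $r\le1$}.
\]
Moreover $|j|^2+|\dif j|\lesssim\bar e$. The Hodge decomposition on $\R^n$ reads $j=\dif\varphi_1+\xi_1$, where $\|\xi_1\|_{L^2}^2\lesssim L$ and $\xi_1=\mathsf K*\dif j$ for a kernel $\mathsf K$ that is homogeneous of degree $1-n$.

Let $\varrho$ be the normalised characteristic function of a cube of side $s=\e^{1/2}$. On bounded sets, $\mathsf K-\varrho*\mathsf K$ has $L^1$ norm $\lesssim s\log\frac1s$. Hence $\|\xi_1-\varrho*\xi_1\|_{L^1(B)}\lesssim sL^2$, and by interpolation $\|\xi_1-\varrho*\xi_1\|_{L^p(B)}\le C_p$.

By Stokes' formula, each component of $\varrho*\dif j$ is $s^{-2}$ times the average of the circulations of $j$ around a family of parallel squares of side $s$. Lemma~\ref{lem_square}~(ii), applied to each $\bar u_a$, gives
\begin{equation}\label{eq_vorticity}
 |\varrho*\dif j|\lesssim L^{-1}\,\varrho'*\bar e,
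\end{equation}
where $\varrho'$ is the sum of the normalised volume and surface measures of the cube. Next, on bounded sets,
\[
 |\mathsf K|*\bar e\lesssim\sum_r r^{1-n}\int_{B_r(\cdot)}\bar e,
\]
with $r\lesssim1$ dyadic. The term of index $r$ has $L^1$ norm $\lesssim rL$ and $L^\infty$ norm at most $C_\beta r^{-1-\beta}L$. Its $L^p$ norm is thus at most $C_\beta Lr^{(2-p-\beta(p-1))/p}$, which is summable for small $\beta$. This proves that $\|\xi_1\|_{L^p(B)}\le C_p$.

Consequently $\dif\varphi_1=j-\xi_1$ is bounded in $L^p(B\setminus\bar\Omega)$. By the Poincar\'e inequality, $\varphi_1$ is at bounded $W^{1,p}$ distance from an element of $\Z^b$ on each component of $B\setminus\bar\Omega$. We extend the difference to a function that is bounded in $W^{1,p}(B)$, subtract it from $\varphi_1$, and extend the result by a constant outside $B$.
\end{proof}

\section{Uniform Sobolev estimates}\label{sec_sobolev}

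\subsection{Distance to the defects}
For a small constant $\eta>0$, which will be fixed in Step~3 below, and $r_0\coloneqq\e^{1/2}$, we define
\[
 d(x)\coloneqq\min\Bigl\{r_1,\ r_0+\dist(x,\Sigma),\ \inf\bigl\{r+|x-y|:r\ge r_0,\ \Theta(y,r)\ge\eta L\bigr\}\Bigr\}.
\]
This function is $1$--Lipschitz and $d\ge r_0$. If $d(x)<r\le r_1^2$, then either $\dist(x,\Sigma)\lesssim r$ or, by Proposition~\ref{prop_monotonicity}~(ii), $\Theta(x,2r)\gtrsim\eta L$. Vitali's covering lemma and \eqref{eq_global} then give
\begin{equation}\label{eq_tube}
 |\{d<r\}|\lesssim r^2/\eta\qquad\text{for $r\le r_1^2$}.
\end{equation}

\begin{theorem}\label{thm_sobolev}
If $[G,G]$ is finite and $g$ is tame, then for every $p<2$ and every $r>0$,
\[
 \int_\Omega|Du|^p\le C_p\qquad\text{and}\qquad\E(u;\Omega\cap\{d>r\})\le C_r,
\]
with constants that do not depend on $\e$ or on the minimiser $u$.
\end{theorem}

The proof takes place on a Whitney decomposition. Let $A=A(n)$ be a large constant and let $\kappa$ be small in terms of $A$, $c_0$ and $\Omega$. We tile $\R^n$ by the maximal closed dyadic cubes $Q$ whose side satisfies $\ell_Q\le\kappa\min_Qd$. Then $\ell_Q$ is comparable to $\kappa d$ on the concentric cube $A^3Q$, and the cubes that meet $A^3Q$ have sides in $[\ell_Q/2,2\ell_Q]$. Sums over $Q$ always run over the finitely many cubes that meet $B$.

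The \emph{open cell} of a point is the open face containing it of a smallest cube that contains it. The open cells form a partition of $\R^n$. Each closed cell is a dyadic cube of some dimension, and its boundary is a union of boundedly many cells.

Our first tool is a deformation that puts all the cells in good position at the same time.

\begin{lemma}\label{lem_grid}
Let $f_1,\dots,f_m\ge0$ be locally summable Borel functions. There is a homeomorphism $\Xi$ of $\R^n$, bi-Lipschitz with constant $2$, such that for every cube $Q$ that meets $B$, every cell $\sigma\subset Q$ and every $i$,
\[
 \Xi(Q)\subset2Q\qquad\text{and}\qquad\int_\sigma f_i\circ\Xi\le C(n,m)\,\ell_Q^{\dim\sigma-n}\int_{2Q}f_i.
\]
\end{lemma}

\begin{proof}
Let $\Xi(x)=x+c\sum_Q\ell_Q\chi_Q(x)a_Q$, where $c=c(n)$ is small, $\chi_Q$ is a standard cut-off equal to $1$ on $Q$ and supported in $\frac{11}{10}Q$, and the $a_Q$ are independent and uniformly distributed in the unit ball. For $x\in Q$, the law of $\Xi(x)$ is carried by $2Q$ and has density at most $C\ell_Q^{-n}$. Each of the inequalities thus holds in the mean.

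Each integral depends on boundedly many $a_Q$, and each $a_Q$ affects boundedly many integrals. We fix the $a_Q$ one after another. By Chebyshev's inequality, this can be done so that each step multiplies the conditional means of the affected integrals by a bounded factor. Each integral is affected by boundedly many steps.
\end{proof}

\subsection{Comparison at a given level}
Let $\varphi$ and $\xi$ be given by Proposition~\ref{prop_phase}, let $\mathcal M$ be the Hardy--Littlewood maximal function of $|\dif\varphi|$, and set
\[
 f_Q\coloneqq\frac1{\ell_Q}+\fint_{2Q}|\xi|,\qquad m_Q\coloneqq f_Q+\Bigl(\frac{\E(u;\Omega\cap2Q)}{|Q|}\Bigr)^{1/2}.
\]

\begin{proposition}\label{prop_level}
For every $\lambda\in(0,1/r_0]$, with a constant that does not depend on $p$,
\begin{equation}\label{eq_level}
 \sum_{m_Q\le\lambda}|Q|m_Q^2\lesssim\sum_{m_Q\le\lambda}|Q|f_Q^2+\lambda\sum_{m_Q>\lambda}|Q|m_Q+\lambda\int_{\Omega\cap\{\mathcal M>\lambda\}}\mathcal M.
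\end{equation}
\end{proposition}

The constructions on skeletons in Step~4 follow those of Luckhaus \cite{Luckhaus} and Canevari \cite{Can17}.

\begin{proof}
We denote by $\bar u$ the map equal to $u$ in $\Omega$ and to $W$ outside.

\step{Step 1. Truncation of the phase.}
If $\mathcal M>\lambda$ throughout $\Omega$, then the left-hand side of \eqref{eq_level} is $\lesssim\lambda^2$ and is controlled by the last term. We assume that this is not the case.

Up to a null set, $\varphi$ is $C\lambda$--Lipschitz on $\{\mathcal M\le\lambda\}$. Let $x\in\Omega$ with $\mathcal M(x)\le\lambda$ and let $y\notin\Omega$. The function $\varphi$ equals $\varphi(y)$ on a fixed proportion of $B_{2|x-y|}(x)$, so the Poincar\'e inequality gives $|\varphi(x)-\varphi(y)|\lesssim\lambda|x-y|$. In particular, the values of $\varphi$ on different components of $\R^n\setminus\bar\Omega$ differ by $\lesssim\lambda$. There is thus a $C\lambda$--Lipschitz function $\psi:\R^n\to\R^b$ that equals $\varphi$ outside $\Omega$ and almost everywhere on $\{\mathcal M\le\lambda\}$.

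We call a cube $Q$ \emph{bad} if $m_Q>\lambda$, and \emph{inner} if $2Q$ meets $\bar\Omega$. We define two families:
\begin{itemize}
\item $\mathcal R$ consists of the inner cubes $Q$ such that $AQ$ meets no bad cube,
\item $\mathcal F$ consists of the cubes contained in $A^2Q'$ for some bad cube $Q'$.
\end{itemize}
If $Q$ is inner and $Q\notin\mathcal R$, then all the cubes that meet $10Q$ belong to $\mathcal F$. Writing $m_Q^*$ for the largest $m_{Q'}$ with $Q'\cap Q\ne\emptyset$, we have
\begin{equation}\label{eq_H}
 \sum_{Q\in\mathcal F}\lambda|Q|(\lambda+m_Q^*)\lesssim H\coloneqq\lambda\sum_{m_Q>\lambda}|Q|m_Q.
\end{equation}

If $Q\in\mathcal R$, then $\ell_Q\ge1/\lambda\ge r_0$ and $d\ge\ell_Q/\kappa$ on $Q$. The definition of $d$ and \eqref{eq_W_in_N} then give
\begin{equation}\label{eq_good_cube}
 \E(u;\Omega\cap2Q)\lesssim\eta L\,\ell_Q^{n-2},\qquad W\in\N\ \text{ and }\ |DW|\lesssim1/\ell_Q\ \text{ on $AQ\setminus\Omega$}.
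\end{equation}
In particular $j=\bar u^*\omega$ on $AQ$.

\step{Step 2. Twisting across thin walls.}
The function
\[
 \tau(x)\coloneqq\min\Bigl\{\tfrac14,\ \lambda\min_Q\bigl(m_Q^{-1}+\dist(x,Q)\bigr)\Bigr\}
\]
is $\lambda$--Lipschitz. On $Q$ we have $\tau\le\lambda/m_Q$. We also have $1/\tau\lesssim1+m_Q^*/\lambda$ there, because the cubes that do not touch $Q$ are at distance $\gtrsim\ell_Q\ge1/m_Q$.

For $s\in[0,\frac12]$ we define a staircase approximation $\theta$ of $\psi$, componentwise, by
\[
 \theta_i\coloneqq\lfloor t_i\rfloor+\frac{(t_i-\lfloor t_i\rfloor-1+\tau)_+}{\tau},\qquad t_i\coloneqq\psi_i+s.
\]
Then $|\theta-\psi|\lesssim1$ and $|D\theta|\lesssim\lambda/\tau$, and $\theta\in\Z^b$ outside $\Omega$. For a given $x$, one has $\theta(x)\notin\Z^b$ only for a set of parameters $s$ of measure $\lesssim\tau(x)$.

Let $v$ be obtained from $\bar u$ and $\theta$ by Lemma~\ref{lem_twist}. Then $v=W$ outside $\Omega$ and $e_\e(v)\le e_\e(\bar u)+Y$, where $Y\coloneqq e_\e(v)\mathbf 1_{\{\theta\notin\Z^b\}}$. The mean of $Y$ over $s$ and $a$ is $\lesssim\tau e_\e(u)+\lambda^2/\tau$ in $\Omega$, and its integral over $Q$ is $\lesssim\lambda|Q|(\lambda+m_Q^*)$. By \eqref{eq_H}, we can fix $s$ and $a$ so that
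\begin{equation}\label{eq_twist_cost}
 \sum_{Q\in\mathcal F}\int_QY\lesssim H.
\end{equation}

\step{Step 3. Choice of the grid.}
We apply Lemma~\ref{lem_grid} to $e_\e(\bar u)$, $e_\e(v)$, $|j-\dif\psi|$, and to a function that rules out the exceptional cells for $\bar u$, $v$, $\psi$ and Lemma~\ref{lem_twist}~(ii). We set $\hat v\coloneqq v\circ\Xi$.

If $\sigma$ is a two-dimensional cell of a cube $Q\in\mathcal R$, then by \eqref{eq_good_cube} the quantity $I$ of Lemma~\ref{lem_square} for $\bar u\circ\Xi$ on $\sigma$ is $\lesssim\eta L+1$. The constant does not depend on $\eta$, and we fix $\eta$ so small that $I\le\eta_0L$. By Lemmas~\ref{lem_square} and~\ref{lem_twist}, $\hat v(\partial\sigma)\subset\N_\delta$ and $\Pi\circ\hat v|_{\partial\sigma}$ is null-homotopic.

Since $|\theta-\psi|\lesssim1$ and $j-\dif\psi=\xi+\dif(\varphi-\psi)$, every edge $\alpha\subset Q$ satisfies
\begin{equation}\label{eq_edge}
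 1+\Bigl|\int_\alpha\hat v^*\omega\Bigr|\lesssim1+\int_\alpha|j-\dif\psi|\circ\Xi\lesssim\ell_Q(f_Q+D_Q),\qquad D_Q\coloneqq\fint_{2Q}|\dif\varphi-\dif\psi|.
\end{equation}
We have $D_Q\lesssim m_Q+\lambda\lesssim\lambda$. Moreover $|\dif\varphi-\dif\psi|$ is $\lesssim\mathcal M$ on $\Omega\cap\{\mathcal M>\lambda\}$ and vanishes almost everywhere else. Hence
\[
 \sum_{Q\in\mathcal R}|Q|D_Q^2\lesssim\lambda\int_{\Omega\cap\{\mathcal M>\lambda\}}\mathcal M.
\]
We denote by $T$ the right-hand side of \eqref{eq_level}, so that $H+\sum_{Q\in\mathcal R}|Q|(f_Q+D_Q)^2\lesssim T$.

\step{Step 4. Tightening.}
A cell is \emph{kept} if it lies in a cube that is not in $\mathcal R$. We leave $\hat v$ unchanged on the kept cells and redefine it on the others, by increasing dimension.

On the edges and vertices of the cubes of $\mathcal R$, the new map is $\beta+\beta^\perp$, with $\beta\in\N$. At each vertex and on each kept edge we take $\beta=\Pi\circ\hat v$. On any other edge, $\beta$ is a shortest path homotopic to $\Pi\circ\hat v$ with fixed endpoints, at constant speed. By Lemma~\ref{lem_group}~(i) and \eqref{eq_edge}, its length is $\lesssim\ell_Q(f_Q+D_Q)$. We take $\beta^\perp=\hat v-\Pi\circ\hat v$ on the kept vertices and edges, $\beta^\perp=0$ at the other vertices, and $\beta^\perp$ affine on the other edges.

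On the boundary of a two-dimensional cell that is not kept, $\beta$ is null-homotopic by Step~3. We extend $\beta$ by Lemma~\ref{lem_group}~(ii), and we extend $\beta^\perp$ homogeneously of degree one. The potential is then $\lesssim|\beta^\perp|^2$. On the remaining cells, which have dimension at least three, we use the homogeneous extension of degree zero; it multiplies the energy of the boundary by $\lesssim\ell_Q$.

Since $\ell_Q\ge\e$, the energy of the new map on $Q\in\mathcal R$ is
\[
 \lesssim|Q|(f_Q+D_Q)^2+\sum_{\sigma\subset Q\text{ kept}}\ell_Q^{n-\dim\sigma}\int_\sigma e_\e(v)\circ\Xi.
\]
If $\sigma$ lies in a cube that is not inner, then $\Xi(\sigma)$ is outside $\bar\Omega$, and its term is $\lesssim\ell_Q^{n-2}\le|Q|f_Q^2$ by \eqref{eq_good_cube}. Otherwise $2Q$ is covered by cubes of $\mathcal F$, and the term is $\lesssim\lambda^2|Q|+\int_{2Q}Y$.

Composing with $\Xi^{-1}$ and using \eqref{eq_H} and \eqref{eq_twist_cost}, we obtain a map $v'\in W^{1,2}_\loc(\R^n)$ such that
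\begin{equation}\label{eq_tightened}
 v'=v\ \text{ outside }\ U\coloneqq\bigcup_{Q\in\mathcal R}\Xi(Q),\qquad\E(v';U)\lesssim T.
\end{equation}

\step{Step 5. Restoring the boundary condition.}
Near $\partial\Omega$ we use the coordinates $(y,t)$, where $y\in\partial\Omega$ and $t$ is the signed distance, positive in $\Omega$. The function
\[
 h(y)\coloneqq\max_{Q\in\mathcal R}\bigl(8\sqrt n\,\ell_Q-\dist(y,Q)\bigr)_+
\]
is $1$--Lipschitz, and $U\setminus\Omega\subset\{-h<t\le0\}$. Thus $v'=W$ where $t\le-h$, and the map
\[
 \tilde u\coloneqq
 \begin{cases}
 W(y,-t)&\text{if $0<t<h$},\\
 v'(y,2t-3h)&\text{if $h\le t<3h$},\\
 v'&\text{elsewhere in $\Omega$}
 \end{cases}
\]
belongs to $W^{1,2}(\Omega)$ and has trace $g$.

The layer $\{-h<t<3h\}$ is contained in $\bigcup_{Q\in\mathcal R}\frac A2Q$. The energy of $W$ on its part outside $\Omega$ is $\lesssim\sum_{Q\in\mathcal R}\ell_Q^{n-2}\lesssim T$. Its part in $\Omega\setminus U$ is covered by sets $\Xi(Q')$, where $Q'$ is inner, is not in $\mathcal R$ and is not bad. The energy of $v$ on this part is $\lesssim H$, by \eqref{eq_H} and \eqref{eq_twist_cost}. Since $\Omega\setminus U$ is covered by cubes of $\mathcal F$, we conclude from \eqref{eq_twist_cost} and \eqref{eq_tightened} that
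\[
 \E(\tilde u;\Omega)\le\E(v';\Omega)+CT\le\E(u;\Omega\setminus U)+CT.
\]

\step{Step 6. Conclusion.}
The minimality of $u$ gives $\E(u;\Omega\cap U)\lesssim T$. Let $Q$ be a cube with $m_Q\le\lambda$. Either $\Omega\cap2Q\subset U$, in which case $|Q|m_Q^2\lesssim|Q|f_Q^2+\E(u;\Omega\cap U\cap2Q)$, or $Q\in\mathcal F$, in which case $|Q|m_Q^2\le\lambda^2|Q|$. Summing these inequalities and using \eqref{eq_H}, we obtain \eqref{eq_level}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm_sobolev}]
Let $p=2-\sigma$ with $0<\sigma\le\frac12$, and let $\mathsf S\coloneqq\sum_Q|Q|m_Q^p$, which is a finite sum. For $\lambda>1/r_0$, the inequality \eqref{eq_level} holds trivially if $L$ is added to its right-hand side, by \eqref{eq_global}. We multiply by $\sigma\lambda^{-1-\sigma}$ and integrate over $(0,+\infty)$. Since $f_Q\le m_Q$, we get
\[
 \mathsf S\lesssim\sum_Q|Q|f_Q^p+\sigma\,\mathsf S+\sigma\int_\Omega\mathcal M^p+Lr_0^\sigma,
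\]
with a constant that does not depend on $\sigma$.

By Jensen's inequality, $\int_\Omega|Du|^p\lesssim\mathsf S$. The form $\dif\varphi$ vanishes outside $\Omega$, and $|\dif\varphi|\lesssim|Du|+|\xi|$ in $\Omega$. The maximal theorem thus gives $\int\mathcal M^p\lesssim\mathsf S+\int|\xi|^p$, uniformly for $p\in[\frac32,2)$. When $\sigma$ is small, the terms $\sigma\,\mathsf S$ can be absorbed, and by \eqref{eq_tube} and Proposition~\ref{prop_phase},
\[
 \mathsf S\lesssim\int_{2B}d^{-p}+\int|\xi|^p+L\e^{\sigma/2}\le C_p.
\]
This proves the first estimate for $p$ close to $2$, and hence for every $p<2$. The cubes that meet $\{d>r\}$ have sides $\gtrsim r$. Their number and their $m_Q$ are thus bounded in terms of $r$, which proves the second estimate.
\end{proof}

\section{Convergence of minimisers}\label{sec_convergence}

\begin{theorem}\label{thm_convergence}
Let $n\ge3$, assume that the commutator subgroup of $\pi_1(\N)$ is finite and let $g$ be tame. Let $\e_k\to0$, and let $u_k$ minimise $\mathcal E_{\e_k}(\cdot\,;\Omega)$ with trace $g$. Then there are a compact set $S\subset\bar\Omega$, with $|\{\dist(\cdot,S)<r\}|\lesssim r^2$ for $r\le1$, and a map $u_*:\Omega\to\N$ such that, up to a subsequence,
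\begin{enumerate}[(i)]
\item $u_k\to u_*$ strongly in $W^{1,p}(\Omega)$ for every $p<2$, and $u_*$ has trace $g$,
\item the energy of $u_k$ is bounded on compact subsets of $\bar\Omega\setminus S$, $u_k\to u_*$ strongly in $W^{1,2}_\loc(\Omega\setminus S)$, and $F(u_k)/\e_k^2\to0$ in $L^1_\loc(\Omega\setminus S)$,
\item $u_*$ is a minimising harmonic map in every ball compactly contained in $\Omega\setminus S$, and it is smooth outside a relatively closed set $S_0\subset\Omega\setminus S$ of dimension at most $n-3$,
\item $e_{\e_k}(u_k)/\log\frac1{\e_k}$ converges weakly to a measure $\mu$ carried by $S$, whose restriction to $\Omega$ is the weight of a stationary rectifiable $(n-2)$--varifold with support $S\cap\Omega$ and density bounded from below,
\item if $F$ is smooth, then $u_k\to u_*$ in $\mathcal C^\infty_\loc(\Omega\setminus(S\cup S_0))$.
\end{enumerate}
\end{theorem}

When $\pi_1(\N)$ is finite, the interior parts of (ii)--(iv) are due to Canevari, Fu and Wang \cite{CFW1}, who also identify the density. Once the energy is locally bounded, the strong convergence is known \cite{Luckhaus,CL}; we recall the argument because $F$ is only continuous here.

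\begin{proof}
The functions $d_k$ associated with $u_k$ are $1$--Lipschitz, so we may assume that they converge locally uniformly to some $d_*$. Let $S\coloneqq\{d_*=0\}\subset\bar\Omega$. The volume bound follows from \eqref{eq_tube}. By Theorem~\ref{thm_sobolev}, the energy is bounded on compact subsets of $\bar\Omega\setminus S$, and up to a subsequence $u_k\rightharpoonup u_*$ in $W^{1,p}(\Omega)$ for every $p<2$. By \eqref{eq_global}, $u_*\in\N$ almost everywhere.

Consider a ball $B'$ compactly contained in $\Omega\setminus S$. For almost every value of its radius, the energies of $u_*$ and of a subsequence of $(u_k)$ on $\partial B'$ are bounded. Given a small $h>0$, Fubini's theorem gives a grid of mesh $h$ on $\partial B'$ whose $i$--skeleton carries an energy at most $Ch^{i+1-n}$, along a further subsequence. On the $1$--skeleton, $u_k\to u_*$ uniformly, and we interpolate across a layer of thickness $h$ by
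\[
 \Pi\bigl((1-t)u_*+tu_k\bigr)+t\bigl(u_k-\Pi(u_k)\bigr),\qquad t\in[0,1].
\]
The other cells of the layer have dimension at least three and are filled by homogeneous extension. The layer has energy at most $Ch+o(1)$. Letting $k\to\infty$ and then $h\to0$, we obtain
\[
 \limsup_{k\to\infty}\mathcal E_{\e_k}(u_k;B')\le\int_{B'}\frac{|Dv|^2}2
\]
along the subsequence, for every $v\in W^{1,2}(B',\N)$ with the trace of $u_*$. As we could have started from any subsequence, this proves (ii) and the minimality of $u_*$. The rest of (iii) is the theorem of Schoen and Uhlenbeck \cite{SU}. Since $Du_k\to Du_*$ in measure, (i) follows from the bounds in $L^p$ for all $p<2$.

By (ii), any limit $\mu$ is carried by $S$. If $x\in S\cap\Omega$, there are $y_k\to x$ and $r_k\to0$ such that $\Theta(y_k,r_k)\ge\eta\log\frac1{\e_k}$. By monotonicity, $\mu(\bar B_r(x))\ge\eta r^{n-2}$ for $r<\dist(x,\partial\Omega)$. The stress-energy tensors $e_{\e_k}(u_k)\,\mathrm{id}-Du_k^\top Du_k$ are divergence-free. After division by $\log\frac1{\e_k}$ they converge to $\mathsf A\mu$, where $\mathsf A$ is symmetric, $-\mathrm{id}\le\mathsf A\le\mathrm{id}$ and $\tr\mathsf A\ge n-2$. By the theorem of Ambrosio and Soner \cite[Theorem~3.8]{AS}, such a divergence-free tensor, with $\mu$ of positive $(n-2)$--dimensional density, is that of a stationary rectifiable varifold. This is (iv), and (v) follows from Theorem~\ref{thm_smooth}.
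\end{proof}

\section{Divergence of minimisers}\label{sec_divergence}

\begin{theorem}\label{thm_divergence}
Let $n\ge3$ and assume that the commutator subgroup of $\pi_1(\N)$ is infinite. There are a smooth bounded domain $\Omega\subset\R^n$, a tame datum $g$ and a sequence $\e_j\to0$ with the following property. If $u_j$ minimises $\mathcal E_{\e_j}(\cdot\,;\Omega)$ with trace $g$, and if $S\subset\Omega$ is relatively closed with $\mathcal H^{n-1}(S)=0$, then there is a compact set $\mathcal K\subset\Omega\setminus S$ such that
\[
 \lim_{j\to\infty}\int_{\mathcal K}|Du_j|=+\infty.
\]
\end{theorem}

\subsection{The domain and the boundary datum}
Some element of $G$ has an infinite conjugacy class. Otherwise the centre would have finite index, and $[G,G]$ would be finite by Schur's theorem. Among these elements we choose $c$ of least length. We represent it by a minimising closed geodesic $\gamma:\R/\Z\to\N$ and take $q\coloneqq\gamma(0)$ as base point.

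The elements with a finite conjugacy class form a normal subgroup. Every factorisation of $c$ therefore has a factor with an infinite class, and
\[
 \Esg(\gamma)=E_*\coloneqq\frac{\len(\gamma)^2}{4\pi}.
\]
We choose loops $\alpha_j:[0,T_j]\to\N$ based at $q$, of speed at most $1$, such that the elements $c_j\coloneqq[\alpha_j]c[\alpha_j]^{-1}$ are pairwise distinct. We also fix generators $s_1,\dots,s_m$ of $G$.

We write $x=(x',z)\in\R^{n-2}\times\mathbb C$ and $z=z_1+iz_2$, and we call $\{z=0\}$ the \emph{axis}. Let $\mathbb B$ be the unit ball of $\R^{n-2}$. The ball
\[
 \Omega_0\coloneqq\{|x'|^2+|z-3|^2<10\}
\]
meets the axis in $\mathbb B\times\{0\}$. Let $K_0\subset\Omega_0\cap\{z_1\ge0\}$ be a smooth compact convex body that has interior points with $|x'|>2$ and whose intersection with $\{z_1=0\}$ is the \emph{flat face} $\{z_1=0,\ |x|\le\frac12\}$. We bore $m$ disjoint tunnels through $K_0$ in the region $\{|x'|>2\}$ and round the corners. Calling $K$ what remains, we set $\Omega\coloneqq\Omega_0\setminus K$.

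Let $g_0=\gamma(\frac{\arg z}{2\pi})$ on $\partial\Omega_0$ and $g_0=q$ on $\partial K_0$. In the $i$-th tunnel and on its wall, let $g_0$ be a Lipschitz function of the coordinate along the tunnel that equals $q$ near both ends and describes a loop of class $s_i$. Then $g_0$ is tame, and it has an extension $W_0$ as in Definition~\ref{def_tame} that equals $q$ on $B_{1/10}$.

We now add perturbations on the flat face. Given $\rho_1=\frac1{100}$, radii $\rho_{j+1}\le\rho_j/10$ and numbers $d_j\in(0,1)$, we set $p_j=(4\rho_j,0,\dots,0)\in\R^{n-2}$ and
\[
 h_j(x')\coloneqq\bigl(\tfrac14\rho_je^{-T_j}-|x'-p_j|\bigr)_+,\qquad D_j\coloneqq\{h_j>0\}.
\]
Let $\tau_j(x)$ be $\log(\rho_j/|x-(p_j,0)|)$ truncated to the interval $[0,T_j]$. We define
\begin{align*}
 A_j&\coloneqq\alpha_j\circ\tau_j-q,\\
 V_j^+&\coloneqq\bigl(\gamma(1-\tfrac{z_2}{h_j})-q\bigr)\bigl(1-\tfrac{|z_1|}{h_j}\bigr)_+&&\text{if $0<z_2<h_j$},\\
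 V_j^-&\coloneqq\bigl(\gamma(1+\tfrac{z_2}{d_jh_j})-q\bigr)\bigl(1-\tfrac{|z_1|}{d_jh_j}\bigr)_+&&\text{if $-d_jh_j<z_2<0$},
\end{align*}
with $V_j^\pm=0$ elsewhere. On the flat face, $V_j^+$ creates a dipole with singularities on $\partial D_j\times\{0\}$, and $A_j$ conjugates its charge to $c_j$. The thin wall $V_j^-$ cancels this dipole. Let $g$ and $g^j$ be the traces of
\[
 W\coloneqq W_0+\sum_{i\ge1}(A_i+V_i^++V_i^-),\qquad W^j\coloneqq W_0+\sum_{i\le j}(A_i+V_i^+)+\sum_{i<j}V_i^-.
\]
Both take their values in $\N$.

The maps $A_j$ and $V_j^\pm$ are supported in the ball of radius $\rho_j$ about $(p_j,0)$, and their derivatives are $\lesssim1/|z|$. Moreover $|DA_j|\le1/|x-(p_j,0)|$, and the Dirichlet energy of $V_j^\pm$ on each plane $\{x'=\mathrm{const}\}$ is bounded independently of $d_j$. Their Dirichlet energies on a ball of radius $r$ are thus $\lesssim\min\{r,\rho_j\}^{n-2}$. Summing over $j$, we see that $g$ and $g^j$ are tame with $\Sigma=(\partial\mathbb B\cup\frac12\bar{\mathbb B})\times\{0\}$, uniformly in all the parameters.

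The datum $g^j$ does not involve $d_j$, $\rho_{j+1}$ or the later parameters. In the next three lemmas $j$ is fixed, constants may depend on $g^j$, and
\[
 E_j\coloneqq E_*\,|\mathbb B\setminus D_j|.
\]

\subsection{Asymptotics for one dipole}

\begin{lemma}\label{lem_upper}
There are uniformly bounded maps $v_\e$ with trace $g^j$ such that $\E(v_\e;\Omega)\le(E_j+o(1))L$ as $\e\to0$.
\end{lemma}

\begin{proof}
Let $k(x')$ be a Lipschitz function that is negative on $D_j$, positive on $\frac34\mathbb B\setminus\bar D_j$ and zero elsewhere, with $|k|=\dist(\cdot,\partial D_j)$ near $\partial D_j$. For a small $\beta>0$ let
\[
 \vartheta\coloneqq\frac{\arg(z+\beta k(x'))}{2\pi}\in(-\tfrac12,\tfrac12].
\]
The map $\gamma\circ\vartheta$ is singular on $\{z=-\beta k\}$. This set lies in $\Omega_1\coloneqq\Omega_0\setminus K_0$ above $\mathbb B\setminus\bar D_j$, and inside $K_0$ above $D_j$. The Dirichlet energy of $\gamma\circ\vartheta$ on the part of $\Omega_1$ at distance more than $\e$ from the singular set is at most $(1+C\beta)E_jL+C_\beta$.

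Let $Z'\coloneqq(\partial\mathbb B\cup\partial D_1\cup\dots\cup\partial D_j)\times\{0\}$, and extend $g^j$ by $q$ to the mouths of the tunnels. We claim that on $\partial\Omega_1\setminus Z'$ the map $\gamma\circ\vartheta$ is joined to $g^j$ by a homotopy whose time derivative is bounded and whose space derivative is at most $C_\beta/\dist(\cdot,Z')$.

On $\partial\Omega_0$ we let $\beta$ decrease to $0$. On $\partial K_0$, the function $\vartheta$ is discontinuous only across $\bar D_j\times\{0\}$, where it jumps by $1$. So does the function $f$ that equals $1-z_2/h_j$ on the part $\{0<z_2<h_j\}$ of the flat face and vanishes elsewhere. We proceed in three stages, with $t\in[0,1]$.
\begin{enumerate}[(a)]
\item The maps $\gamma((1-t)\vartheta+tf)$ join $\gamma\circ\vartheta$ to $q+V_j^+$.
\item The maps $\alpha_j(\max\{(1-t)T_j,\tau_j\})+V_j^+$ join the latter to $q+A_j+V_j^+$.
\item For each $i<j$, we create $A_i$ through $\alpha_i(t\tau_i)$. We then create $V_i^++V_i^-$ through $\gamma(tf_i)$, where $f_i$ is the real phase that appears in the definition of $V_i^\pm$; it is continuous off $\partial D_i\times\{0\}$.
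\end{enumerate}
This proves the claim.

We define a map $U$ into $\N$ by this homotopy in a collar of $\partial\Omega_1$ of width $\kappa$, by $\gamma\circ\vartheta$ composed with a $(1+C\kappa)$--bi-Lipschitz diffeomorphism on the rest of $\Omega_1$, and by $g_0$ in the tunnels. It has trace $g^j$. It satisfies $|DU|\le C_{\beta,\kappa}/\dist(\cdot,Z)$, where $Z$ is the union of $Z'\times[0,\kappa]$ and of the displaced singular set. We set
\[
 v_\e\coloneqq\chi U+(1-\chi)W^j,\qquad\chi\coloneqq\min\{1,\dist(\cdot,Z)/\e\}.
\]
The $\e$--neighbourhood of $Z$ contributes a bounded energy, and the collar contributes at most $C_\beta\kappa L+C_{\beta,\kappa}$. We conclude by letting $\e\to0$, then $\kappa\to0$, then $\beta\to0$, and by a diagonal argument.
\end{proof}

\begin{lemma}\label{lem_concentration}
If $\e_k\to0$, if $v_k$ has trace $g^j$ and if $\mathcal E_{\e_k}(v_k;\Omega)\le(E_j+o(1))\log\frac1{\e_k}$, then the energy of $v_k$ is $o(\log\frac1{\e_k})$ on every compact subset of
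\[
 O\coloneqq\bar\Omega\setminus\{z=0,\ x'\notin D_j\}.
\]
\end{lemma}

\begin{proof}
Let $\mu$ be a weak limit of $e_{\e_k}(v_k)/\log\frac1{\e_k}$ on $\bar\Omega$, so that $\mu(\bar\Omega)\le E_j$. For $t\in[0,\frac1{100}]$ and $y\in\mathbb B\setminus\bar D_j$, consider the disk
\[
 z\mapsto\bigl((1+t|z|^2)y,z\bigr),\qquad|z|\le7.
\]
It avoids the tunnels, and it meets the axis only at $(y,0)$. For almost every $y$, it is transversal to $\partial K_0$ and avoids $Z'$.

The homotopies (b) and (c), together with a contraction of $f$, show that $g^j$ is null-homotopic on $\partial K_0\setminus(Z'\cup(\bar D_j\times\{0\}))$. We can therefore extend $v_k$ to the part of the disk in $K_0$ by a Lipschitz map into $\N$ that does not depend on $k$. Outside $\Omega_0$ we extend $v_k$ by $\gamma(\frac{\arg z}{2\pi})$. By \eqref{eq_planar}, the energy of $v_k$ on the part of the disk in $\Omega$, computed in the variable $z$, is at least $(E_*-o(1))\log\frac1{\e_k}$.

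We integrate over $y$ and use Fatou's lemma. For $t=0$, the potential and the $z$--derivatives above $\mathbb B\setminus D_j$ already account for $(E_j-o(1))\log\frac1{\e_k}$. Hence $\mu(\{x'\in D_j\})=0$ and $\int_\Omega|D_{x'}v_k|^2=o(\log\frac1{\e_k})$. For $t>0$, the latter estimate and the change of variables $x'=(1+t|z|^2)y$ give
\[
 \int(1+t|z|^2)^{2-n}\,\dif\mu\ge E_j\ge\mu(\bar\Omega).
\]
Thus $\mu$ is carried by the axis, and $\mu(O)=0$.
\end{proof}

We fix a base point on $\partial K\cap\{x'=0\}$, on the side opposite to the flat face. Let $\Gamma^j$ be the bouquet in $\partial K$ made of the following loops. The first goes to the plane $\{x'=p_j\}$, runs once around the section of $K_0$ by this plane, and comes back. The others stay away from the flat face and pass through one tunnel each. With suitable orientations, the image of $\Gamma^j$ by $g^j$ represents $(c_j,s_1,\dots,s_m)$.

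The bouquet $\Gamma^j$ meets the axis only at $(p_j,0)\in O$. We push it off $\partial K$ and then slide its first loop from $x'=p_j$ to $x'=0$. This shows that it is homotopic in $O$ to a polygonal bouquet $\Gamma\subset\Omega\setminus\{z=0\}$ that does not depend on $j$ or on the parameters. We fix $\rho>0$ such that $\Gamma+\bar B_\rho\subset\Omega\setminus\{z=0\}$.

Let $\Lambda_j$ be the infimum of the lengths of the bouquets in $\N$ that represent $(c_j,s_1,\dots,s_m)$ up to a simultaneous conjugation. An element that commutes with every $s_i$ is central, so these tuples are pairwise non-conjugate. Bouquets of bounded length fall into finitely many free homotopy classes, and therefore
\begin{equation}\label{eq_Lambda}
 \lim_{j\to\infty}\Lambda_j=+\infty.
\end{equation}

\begin{lemma}\label{lem_length}
If the maps $v_k$ of Lemma~\ref{lem_concentration} are uniformly bounded, then
\[
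 \lim_{k\to\infty}\Bigl|\Bigl\{a\in B_\rho:\int_{\Gamma+a}|Dv_k|<\Lambda_j/C_\Pi\Bigr\}\Bigr|=0,\qquad C_\Pi\coloneqq\sup_{\N_\delta}|D\Pi|.
\]
\end{lemma}

\begin{proof}
The datum $g^j$ is locally Lipschitz on $O\cap\partial\Omega$. Composing it with the nearest point projection onto $\partial\Omega$, we extend $v_k$ to an open neighbourhood $O'$ of $O$. The conclusion of Lemma~\ref{lem_concentration} remains true in $O'$.

Let $(H_t)_{t\in[0,1]}$ be a Lipschitz homotopy in $O'$ from a copy of $\Gamma^j$, pushed slightly inside $K$, to $\Gamma$, which is constant for $t$ near $1$. Let $\chi>0$ be a Lipschitz function with $\chi(1)=1$. We take it so small away from $t=1$ that, for $a\in B_\rho$, the homotopies $H_t+\chi(t)a$ stay in a compact subset of $O'$ and start inside $K$.

Each loop of the bouquet sweeps out a square. The mean over $a$ of the quantity $I$ of Lemma~\ref{lem_square}, for the composition of $v_k$ with this square, is $o(\log\frac1{\e_k})$. Hence Lemma~\ref{lem_square}~(i) applies to all the $m+1$ squares, for $a$ outside a set whose measure tends to $0$. The squares share the edge swept out by the base point. Thus $v_k\in\N_\delta$ on $\Gamma+a$, and $\Pi\circ v_k|_{\Gamma+a}$ represents $(c_j,s_1,\dots,s_m)$ up to a simultaneous conjugation.
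\end{proof}

\subsection{Choice of the scales}

\begin{proof}[Proof of Theorem~\ref{thm_divergence}]
Assume that $\rho_1,\dots,\rho_j$ and $d_1,\dots,d_{j-1}$ have been chosen, so that $g^j$ is determined. Arguing by contradiction with Lemma~\ref{lem_length}, we find $\beta_j>0$ such that, for all small $\e$, every map $v$ with trace $g^j$, $|v|\lesssim1$ and $\E(v;\Omega)\le(E_j+\beta_j)L$ satisfies
\begin{equation}\label{eq_long}
 \Bigl|\Bigl\{a\in B_\rho:\int_{\Gamma+a}|Dv|<\Lambda_j/C_\Pi\Bigr\}\Bigr|\le\frac1j.
\end{equation}

Suppose that $d_j\le\e$ and $\rho_{j+1}\le\e$. Whatever the later parameters, the map $V\coloneqq W-W^j$ satisfies $|V|\lesssim1$ and $\int|DV|^2\lesssim1$. It is supported in a set of measure $\lesssim\e^2$ that lies within distance $\e$ of the axis. Hence, for every bounded $v$ and $\beta\in(0,1)$,
\[
 \E(v\pm V;\Omega)\le(1+\beta)\,\E(v;\Omega)+C/\beta.
\]
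If $u$ is a minimiser with trace $g$, then $u-V$ has trace $g^j$. Comparing $u$ with $v_\e+V$, where $v_\e$ is given by Lemma~\ref{lem_upper}, we get
\[
 \E(u-V;\Omega)\le(1+\beta)^2(E_j+o(1))L+C/\beta.
\]
For small $\beta$ and then small $\e$, the right-hand side is at most $(E_j+\beta_j)L$, and $V=0$ on $\Gamma+B_\rho$. We fix such an $\e=\e_j<1/j$, and then $d_j\le\e_j$ and $\rho_{j+1}\le\min\{\e_j,\rho_j/10\}$. This defines $g$ by induction, and every minimiser $u_j$ of $\mathcal E_{\e_j}$ with trace $g$ satisfies \eqref{eq_long}.

If $\mathcal H^{n-1}(S)=0$, then the projection of $S$ along each segment of $\Gamma$ is negligible, so that $\Gamma+a$ avoids $S$ for almost every $a$. Since $S$ is relatively closed, there is a closed ball $B'\subset B_\rho$ such that $\mathcal K\coloneqq\Gamma+B'$ avoids $S$. By Fubini's theorem, \eqref{eq_long} and \eqref{eq_Lambda},
\[
 \int_{\mathcal K}|Du_j|\gtrsim\int_{B'}\int_{\Gamma+a}|Du_j|\,\dif a\ge\Bigl(|B'|-\frac1j\Bigr)\frac{\Lambda_j}{C_\Pi}\longrightarrow+\infty.\qedhere
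\]
\end{proof}

Theorems~\ref{thm_convergence} and~\ref{thm_divergence} give the announced characterisation.

\begin{corollary}
Let $n\ge3$ and let $F$ satisfy \eqref{hyp_nondeg} and \eqref{hyp_radial}. The following are equivalent:
\begin{enumerate}[(i)]
\item the commutator subgroup of $\pi_1(\N)$ is finite,
\item the conclusions of Theorem~\ref{thm_convergence} hold for every smooth bounded domain and every tame datum,
\item for every smooth bounded domain and every tame datum, each sequence of minimisers with $\e_k\to0$ has a subsequence that is bounded in $W^{1,1}_\loc(\Omega\setminus S)$ for some relatively closed set $S$ with $\mathcal H^{n-1}(S)=0$.
\end{enumerate}
\end{corollary}

\section{Higher-order convergence of solutions}\label{sec_smooth}

In this section $n\ge2$ and $\N$ is arbitrary.

\begin{theorem}\label{thm_smooth}
Assume that $F$ is smooth and satisfies \eqref{hyp_nondeg}. Let $\e_k\to0$, and let $u_k$ be uniformly bounded solutions of
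\[
 \Delta u_k=\frac{\nabla F(u_k)}{\e_k^2}
\]
in an open set $U\subset\R^n$. If $u_k$ converges in $W^{1,2}_\loc(U)$ to a smooth map $u_*$ and $F(u_k)/\e_k^2\to0$ in $L^1_\loc(U)$, then $u_k\to u_*$ in $\mathcal C^\infty_\loc(U)$.
\end{theorem}

The conclusion is due to Bethuel, Brezis and H\'elein \cite{BBH} for the circle and to Nguyen and Zarnescu \cite{NZ} for the Landau--de Gennes potential. For general potentials, uniform convergence was proved in \cite{CLR} and $\mathcal C^{1,\alpha}$ convergence in the plane in \cite{MRVS}. In particular, Theorem~\ref{thm_smooth} applies away from the singularities to the planar minimisers of \cite{MRVS}. As in \cite{NZ} we use the maximum principle, but we apply it to a system for the normal component whose structure is preserved by differentiation.

\begin{proof}
We drop the index $k$, and all the bounds below are local. For bounded $y$ we have $D^2F(y)\ge-C\dist(y,\N)$, and near $\N$ we have $|\nabla F|\ge c\dist(\cdot,\N)$. Hence
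\[
 \Delta e_\e(u)\ge\frac{|\nabla F(u)|^2}{\e^4}-C\frac{\dist(u,\N)|Du|^2}{\e^2}\ge-Ce_\e(u)^2,
\]
where away from $\N$ we have used that $\e^{-2}\le Ce_\e(u)$. This inequality and the monotonicity formula give the classical small energy estimate \cite{CS,CLR}: if $r^{2-n}\E(u;B_r)$ is small enough, then $e_\e(u)\le Cr^{-2}$ on $B_{r/2}$. By our assumptions, $e_\e(u)$ is thus bounded, and $\dist(u,\N)\le C\e$.

For $y$ near $\N$, let $h(y)\coloneqq y-\Pi(y)$, let $P(y)$ be the orthogonal projection onto $T_{\Pi(y)}\N$, and set
\[
 \mathsf A(y)\coloneqq P(y)+\int_0^1D^2F\bigl(\Pi(y)+th(y)\bigr)\,\dif t,\qquad\mathsf B(y)\coloneqq P(y)+Dh(y)\mathsf A(y).
\]
Since $Ph=0$, we have $\nabla F=\mathsf Ah$ and $Dh\,\nabla F=\mathsf Bh$. On $\N$ we have $\mathsf B=P+D^2F$, which is positive definite by \eqref{hyp_nondeg}. Hence $\mathsf B(u)\xi\cdot\xi\ge c|\xi|^2$. The function $w\coloneqq h(u)/\e^2$ satisfies
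\begin{equation}\label{eq_system}
 \Delta u=\mathsf A(u)w,\qquad-\e^2\Delta w+\mathsf B(u)w=-\sum_{i=1}^nD^2h(u)[\partial_iu,\partial_iu].
\end{equation}

We use the following observation. Assume that $-\e^2\Delta Z+\mathsf B(u)Z$ is bounded and that $|Z|\le C\e^{-m}$ on a cube $(-r,r)^n$. Then $-\e^2\Delta|Z|^2+c|Z|^2\le C$. Comparison with
\[
 C+C\e^{-2m}\sum_{i=1}^n\frac{\cosh(\sqrt c\,x_i/\e)}{\cosh(\sqrt c\,r/\e)}
\]
shows that $Z$ is bounded on every smaller cube. The polynomial bound is available for all the derivatives of $w$, because $|D^iu|\le C_i\e^{-i}$ by rescaling the equation.

Taking $Z=w$, we see that $\Delta u$ is bounded, and hence that $u$ is bounded in $\mathcal C^{1,1/2}$. Assume now that $u$ is bounded in $\mathcal C^{l+1,1/2}$ for some $l\ge0$. We apply the observation successively to $Z=Dw,\dots,D^lw$, and then to $Z=(D^lw(\cdot+y)-D^lw)/|y|^{1/2}$. At each step, the second equation in \eqref{eq_system} gives an equation of the required form, whose right-hand side involves only quantities that are already bounded. Thus $w$ is bounded in $\mathcal C^{l,1/2}$. By the first equation in \eqref{eq_system} and the Schauder estimates, $u$ is bounded in $\mathcal C^{l+2,1/2}$. The conclusion follows by induction and the Ascoli--Arzel\`a theorem.
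\end{proof}

\begin{thebibliography}{99}

\bibitem{AF} E. Acerbi and N. Fusco, \emph{Semicontinuity problems in the calculus of variations}, Arch. Rational Mech. Anal. \textbf{86} (1984), 125--145.

\bibitem{AS} L. Ambrosio and H. M. Soner, \emph{A measure theoretic approach to higher codimension mean curvature flows}, Ann. Scuola Norm. Sup. Pisa Cl. Sci. (4) \textbf{25} (1997), 27--49.

\bibitem{BBBO} F. Bethuel, J. Bourgain, H. Brezis and G. Orlandi, \emph{$W^{1,p}$ estimates for solutions to the Ginzburg--Landau equation with boundary data in $H^{1/2}$}, C. R. Acad. Sci. Paris S\'er. I \textbf{333} (2001), 1069--1076.

\bibitem{BBH} F. Bethuel, H. Brezis and F. H\'elein, \emph{Ginzburg--Landau vortices}, Birkh\"auser, 1994.

\bibitem{BBO} F. Bethuel, H. Brezis and G. Orlandi, \emph{Asymptotics for the Ginzburg--Landau equation in arbitrary dimensions}, J. Funct. Anal. \textbf{186} (2001), 432--520.

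\bibitem{BOS} F. Bethuel, G. Orlandi and D. Smets, \emph{Improved estimates for the Ginzburg--Landau equation: the elliptic case}, Ann. Sc. Norm. Super. Pisa Cl. Sci. (5) \textbf{4} (2005), 319--355.

\bibitem{BBM} J. Bourgain, H. Brezis and P. Mironescu, \emph{$H^{1/2}$ maps with values into the circle: minimal connections, lifting, and the Ginzburg--Landau equation}, Publ. Math. Inst. Hautes \'Etudes Sci. \textbf{99} (2004), 1--115.

\bibitem{BVV} B. Bulanyi, J. Van Schaftingen and B. Van Vaerenbergh, \emph{Limiting behavior of minimizing $p$-harmonic maps in 3d as $p$ goes to $2$ with finite fundamental group}, arXiv:2401.03583.

\bibitem{Can15} G. Canevari, \emph{Biaxiality in the asymptotic analysis of a 2D Landau--de Gennes model for liquid crystals}, ESAIM Control Optim. Calc. Var. \textbf{21} (2015), 101--137.

\bibitem{Can17} G. Canevari, \emph{Line defects in the small elastic constant limit of a three-dimensional Landau--de Gennes model}, Arch. Ration. Mech. Anal. \textbf{223} (2017), 591--676.

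\bibitem{CFW1} G. Canevari, H. Fu and W. Wang, \emph{Asymptotics of minimizers for Ginzburg--Landau-type functionals in high dimensions}, arXiv:2605.04442.

\bibitem{CFW2} G. Canevari, H. Fu and W. Wang, \emph{Singular limits for three-dimensional global minimizers of Ginzburg--Landau-type functionals: uniform estimates and singular sets}, arXiv:2606.27691.

\bibitem{CO} G. Canevari and G. Orlandi, \emph{Topological singular set of vector-valued maps, II: $\Gamma$-convergence for Ginzburg--Landau type functionals}, Arch. Ration. Mech. Anal. \textbf{241} (2021), 1065--1135.

\bibitem{CS} Y. Chen and M. Struwe, \emph{Existence and partial regularity results for the heat flow for harmonic maps}, Math. Z. \textbf{201} (1989), 83--103.

\bibitem{CL} A. Contreras and X. Lamy, \emph{Singular perturbation of manifold-valued maps with anisotropic energy}, Anal. PDE \textbf{15} (2022), 1531--1560.

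\bibitem{CLR} A. Contreras, X. Lamy and R. Rodiac, \emph{On the convergence of minimizers of singular perturbation functionals}, Indiana Univ. Math. J. \textbf{67} (2018), 1665--1682.

\bibitem{Fuglede} B. Fuglede, \emph{Extremal length and functional completion}, Acta Math. \textbf{98} (1957), 171--219.

\bibitem{HKL} R. Hardt, D. Kinderlehrer and F.-H. Lin, \emph{Existence and partial regularity of static liquid crystal configurations}, Comm. Math. Phys. \textbf{105} (1986), 547--570.

\bibitem{HL} R. Hardt and F.-H. Lin, \emph{Mappings minimizing the $L^p$ norm of the gradient}, Comm. Pure Appl. Math. \textbf{40} (1987), 555--588.

\bibitem{JS} R. L. Jerrard and H. M. Soner, \emph{The Jacobian and the Ginzburg--Landau energy}, Calc. Var. Partial Differential Equations \textbf{14} (2002), 151--191.

\bibitem{KU} Y. Kawaguchi and M. Ueda, \emph{Spinor Bose--Einstein condensates}, Phys. Rep. \textbf{520} (2012), 253--381.

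\bibitem{Lewis} J. L. Lewis, \emph{On very weak solutions of certain elliptic systems}, Comm. Partial Differential Equations \textbf{18} (1993), 1515--1537.

\bibitem{LR} F.-H. Lin and T. Rivi\`ere, \emph{Complex Ginzburg--Landau equations in high dimensions and codimension two area minimizing currents}, J. Eur. Math. Soc. \textbf{1} (1999), 237--311; erratum, \textbf{2} (2000), 87--91.

\bibitem{Luckhaus} S. Luckhaus, \emph{Partial H\"older continuity for minima of certain energies among maps into a Riemannian manifold}, Indiana Univ. Math. J. \textbf{37} (1988), 349--367.

\bibitem{Mermin} N. D. Mermin, \emph{The topological theory of defects in ordered media}, Rev. Modern Phys. \textbf{51} (1979), 591--648.

\bibitem{MRVS} A. Monteil, R. Rodiac and J. Van Schaftingen, \emph{Ginzburg--Landau relaxation for harmonic maps on planar domains into a general compact vacuum manifold}, Arch. Ration. Mech. Anal. \textbf{242} (2021), 875--935; numbering as in arXiv:2008.13512.

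\bibitem{NZ} L. Nguyen and A. Zarnescu, \emph{Refined approximation for minimizers of a Landau--de Gennes energy functional}, Calc. Var. Partial Differential Equations \textbf{47} (2013), 383--432.

\bibitem{Rob} D. J. S. Robinson, \emph{A course in the theory of groups}, 2nd ed., Springer, 1996.

\bibitem{SU} R. Schoen and K. Uhlenbeck, \emph{A regularity theory for harmonic maps}, J. Differential Geom. \textbf{17} (1982), 307--335.

\bibitem{Struwe} M. Struwe, \emph{On the asymptotic behavior of minimizers of the Ginzburg--Landau model in 2 dimensions}, Differential Integral Equations \textbf{7} (1994), 1613--1624.

\end{thebibliography}

\end{document}
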